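# Every action of a mapping class group or of Out(Fₙ) is stably W\*-superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free ergodic probability measure preserving action of $\mathrm{Out}(F_n)$, $n\ge3$, or of a mapping class group of genus at least $3$, is stably W\*-superrigid. In particular there are property (T) groups all of whose actions are stably W\*-superrigid. The main step is a uniqueness theorem for group measure space Cartan subalgebras that uses neither a deformation nor weak amenability.

## 1. Introduction

An *action* on a probability space always means a free ergodic measure preserving action of a countable group. An action $\Gamma\curvearrowright X$ is *stably W\*-superrigid* if every isomorphism between an amplification of $L^\infty(X)\rtimes\Gamma$ and a factor $L^\infty(Y)\rtimes\Lambda$ comes from a stable conjugacy of the actions, up to an inner automorphism and a $\mathbb T$-valued $1$-cocycle [HPV, Definition 2].

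### Previous results

Houdayer, Popa and Vaes [HPV] found the first groups all of whose actions are stably W\*-superrigid, namely certain amalgams $\mathrm{PSL}_n(\mathbb Z)*_\Sigma\mathrm{PSL}_n(\mathbb Z)$. Uniqueness of Cartan subalgebras was later proved for all actions of free and hyperbolic groups by Popa and Vaes [PV14], and of a large class of amalgams by Ioana [Io]. These results led to further groups all of whose actions are stably W\*-superrigid:

- central quotients of braid groups, and non-exceptional mapping class groups of genus at most $2$ (Chifan–Ioana–Kida [CIK]);
- most surface braid groups, and most Torelli groups and Johnson kernels of genus $1$ (Chifan–Kida [CK]);
- generalized Higman groups (Horbez–Huang [HoHu]).

Orbit equivalence superrigidity is known for mapping class groups of every genus (Kida [Ki10]) and for $\mathrm{Out}(F_n)$ (Guirardel–Horbez [GH]). In genus at least $3$, the best W\*-rigidity theorem I know is due to Horbez, Huang and Lécureux [HHL], building on [BIP]. It requires the unknown action $\Lambda\curvearrowright Y$ to be weakly compact. For $\mathrm{Out}(F_n)$, the introduction of [GH] asks to what extent an action is determined by its von Neumann algebra.

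### New results

**Theorem A.** *Let $\Gamma$ be a finite index subgroup of either*

1. *the extended mapping class group of an orientable surface of genus $g\ge3$ with $k\geq 0$ punctures, or*
2. *$\mathrm{Out}(F_n)$ with $n\ge3$.*

*Then every action of $\Gamma$ is stably W\*-superrigid.*

The group $\mathrm{Out}(F_n)$ has property (T) for $n\ge5$ [KNO, KKN]. To my knowledge, these are the first infinite property (T) groups for which the conclusion of [HPV] is known.

Theorem A comes from a general criterion. Let $\Gamma$ act on a connected Gromov hyperbolic graph $Z$ with base point $o$. A subgroup is *elliptic* if its orbits are bounded. A loxodromic element $t$ is *WPD* if for every $r$ there is $n\geq1$ such that only finitely many elements of $\Gamma$ move both $o$ and $t^no$ by at most $r$.

A Borel action on a standard Borel space $\mathcal E$ is *universally amenable* if it is Zimmer amenable for every quasi-invariant probability measure $\nu$. Equivalently [ADR], for each such $\nu$ there are Borel maps $\eta_k:\mathcal E\to\mathrm{Prob}(\Gamma)$ with
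$$\int\|\eta_k(gx)-g\,\eta_k(x)\|_1\,d\nu(x)\to0\qquad(g\in\Gamma).\tag{1}$$

**Definition.** A *boundary structure* for $\Gamma\curvearrowright Z$ consists of

- a compact metrizable $\Gamma$-space $\Omega$, a point $x_0\in\Omega$ and a closed invariant subset $\partial\Omega$;
- a universally amenable $\Gamma$-space $\mathcal E$;
- a countable $\Gamma$-set $\mathcal D$ all of whose stabilizers $\Gamma_d$ are elliptic;
- an equivariant Borel map $\theta:\partial\Omega\to\mathcal E\sqcup\mathcal D$.

These must satisfy the following condition.

**(S)** If $g_n\to\infty$ in $\Gamma$, $h\in\Gamma$, $g_nx_0\to x$ and $g_nhx_0\to y$, then $x,y\in\partial\Omega$ and $\theta(x)=\theta(y)$.

Boundary structures restrict to subgroups. Call $\Gamma$ *admissible* if it contains two commuting nonamenable subgroups and acts on a hyperbolic graph with a WPD element and a boundary structure.

**Theorem B.** *Let $\Gamma$ be admissible. Let $\Gamma\curvearrowright(A,\tau)$ be a trace preserving action on an amenable von Neumann algebra such that $M=A\rtimes\Gamma$ is a factor. If $p\in M$ is a nonzero projection and $pMp=B\rtimes\Lambda$ with $B$ amenable, then $B\prec_MA$.*

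*In particular, for every action $\Gamma\curvearrowright X$, every amplification of $L^\infty(X)\rtimes\Gamma$ has a unique group measure space Cartan subalgebra up to unitary conjugacy.*

We show in Section 7 that a subgroup of a mapping class group, or of $\mathrm{Out}(F_n)$, is admissible as soon as it contains two commuting nonamenable subgroups and a pseudo-Anosov, respectively fully irreducible, element. As in [HPV], the uniqueness concerns group measure space Cartan subalgebras. No claim is made about arbitrary Cartan subalgebras.

### Method and credits

We transfer information to $\Lambda$ through the comultiplication, as in [PV10, HPV]. The deformation used there is replaced by two results.

Proposition 5 is a relative solidity theorem. It combines the idea of Ozawa's argument [Oz] with the splitting of a boundary into an amenable part and a reducible part, as in [Ki08, GHL].

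Proposition 4 is the main new tool. It says that the normalizer of a regular amenable subalgebra cannot escape to infinity along an elliptic subgroup, unless the subalgebra intertwines into $A$. Its use of equivariant completely positive maps is inspired by [BC, BIP].

## 2. Conventions

Tracial von Neumann algebras have separable predual, and "ucp" means unital completely positive. Let $M=N\rtimes\Gamma$ be a tracial crossed product, with canonical unitaries $u_g$. We write $a^\circ$ for right multiplication by $a\in M$ on $L^2(M)$.

A function $f\in\ell^\infty(\Gamma)$ acts on $L^2(M)$ by $m_f(au_g)=f(g)au_g$ for $a\in N$. The operator $m_f$ commutes with $N$ and $N^\circ$, and $u_gm_fu_g^*=m_{g\cdot f}$. For $S\subset\Gamma$ put $\chi_S=m_{1_S}$. For a subgroup $H$, the projection $\chi_H$ implements $E_{N\rtimes H}$.

Let $P\subset pMp$ and $Q\subset M$ be unital von Neumann subalgebras. By Popa's theorem [Po06b, Section 2], $P\prec_MQ$ is equivalent to each of the following.

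- There is no sequence of unitaries $w_n\in P$ with $\|E_Q(xw_ny)\|_2\to0$ for all $x,y\in M$.
- The algebra $P'\cap p\langle M,e_Q\rangle p$ contains a nonzero positive element of finite trace.

In particular, if $P\prec_MQ$ then $p\langle M,e_Q\rangle p$ has a $P$-central state.

**Lemma 1.** *Let $H<\Gamma$. Let $T\ne0$ be a positive operator on $L^2(M)p$ that commutes with $N\rtimes H$ and with $P^\circ$, and satisfies $\sum_{g\in\Gamma/H}u_gTu_g^*\le1$. Then $P\prec_MN\rtimes H$.*

*Proof.* Extend $T$ by zero to $L^2(M)$, and let $J$ be the canonical conjugation. Then $JTJ\in P'\cap p\langle M,e_{N\rtimes H}\rangle p$, and
$$\mathrm{Tr}(JTJ)=\sum_{g\in\Gamma/H}\langle JTJu_g,u_g\rangle=\sum_{g\in\Gamma/H}\langle u_gTu_g^*1,1\rangle\le1.\qquad\square$$

## 3. Wandering sets for elliptic subgroups

In this section $\Gamma$ is nonamenable and acts on a hyperbolic graph $Z$ with a WPD element $t$.

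**Lemma 2.** *Every elliptic subgroup is contained in an elliptic subgroup $H$ for which there are $W\subset\Gamma$, $c\in\mathbb N$ and $\gamma\in\Gamma$ with the following properties.*

- **(W1)** *Each element of $\Gamma$ lies in $hW$ for at most $c$ elements $h\in H$.*
- **(W2)** *For every $g\notin H$ there is a finite set $F\subset H$ with $g(H\setminus F)W\cap(H\setminus F)W=\emptyset$.*
- **(W3)** *The sets $\gamma^n(\Gamma\setminus W)$, $n\ge0$, are pairwise disjoint.*
- **(W4)** *The group $H\cap\gamma^nH\gamma^{-n}$ is finite for all $n\ge1$.*

*Proof.* By [BFu, Proposition 6], $\Gamma$ contains two independent loxodromic elements. We use the following standard consequences. The limit set $\mathcal L\subset\partial Z$ has no isolated points, and $\Gamma$ acts minimally on it. Every nonempty open subset of $\mathcal L$ contains both fixed points $s^\pm$ of some loxodromic element $s$. Loxodromic elements act on $Z\cup\partial Z$ with north–south dynamics.

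Write $(x|y)$ for the Gromov product at $o$, and fix $\delta$ with $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$. Put
$$(z|t^+)=\liminf_m\,(z|t^mo),\qquad U(R)=\{z\in Z:(z|t^+)\ge R\}.$$

*Step 1. For every $r$ there are a number $R(r)$ and a finite set $\Phi(r)\subset\Gamma$ such that*
$$d(o,go)\le r,\quad z,z'\in U(R(r)),\quad(gz|z')\ge R(r)\quad\Longrightarrow\quad g\in\Phi(r).\tag{2}$$

Since $(t^no)$ is a quasi-geodesic, there is $C\geq0$ with $(t^no|t^+)\ge d(o,t^no)-C$ for all $n\ge0$. Take $n$ as in the WPD condition for the constant $3r+2C+6\delta$. Put $y=t^no$ and $R=R(r)=d(o,y)$.

Under the hypotheses of (2), both $(y|z)$ and $(y|z')$ are at least $R-C-\delta$. Hence $(gy|gz)\ge R-C-\delta-r$. The chain $gy,gz,z',y$ gives $(gy|y)\ge R-C-r-3\delta$. Since $d(o,gy)\le R+r$, we get $d(y,gy)\le3r+2C+6\delta$. Only finitely many $g$ with $d(o,go)\le r$ satisfy this.

*Step 2. The kernel $K$ of $\Gamma\curvearrowright\mathcal L$ is finite, and every $g\notin K$ has a nowhere dense fixed set in $\mathcal L$.* (Compare [AD].)

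Let $G_O$ be the pointwise stabilizer of a nonempty open set $O\subset\mathcal L$. To see that $G_O$ is finite, translate $O$ so that $t^+\in O$. The elements of $G_O$ fix three given boundary points, so they move $o$ by a bounded amount. They also fix $t^+$, so (2) applies with $z=z'=t^mo$ and $m$ large.

Now choose a loxodromic $s$ with $s^+\in O$. After shrinking $O$ and replacing $s$ by a power, we have $sO\subset O$. Then $G_O\subset G_{sO}=sG_Os^{-1}$, and equality holds by finiteness. Thus $G_O$ fixes $\bigcup_ns^{-n}O\supset\mathcal L\setminus\{s^-\}$ pointwise. So $G_O=K$, which proves Step 2.

*Step 3. Construction of $W$.* Multiplying the given subgroup by $K$, we get an elliptic subgroup $H\supset K$. Put
$$r=\sup_{h\in H}d(o,ho),\quad R_0=R(r),\quad R_1=R_0+r+\delta,$$
$$r_2=2R_1+2r,\quad R_2=\max\{R_1+1,R(r_2)\}.$$

The set $U(R_2)$ contains the intersection with $Z$ of a neighbourhood of $t^+$. By Step 2 there is therefore an open set $O\subset Z\cup\partial Z$ that meets $\mathcal L$, with $O\cap Z\subset U(R_2)$ and $kO\cap O=\emptyset$ for all $k\in\Phi(r_2)\setminus K$. Let $W=\{g\in\Gamma:go\in O\}$. Then
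$$d(o,ko)\le r_2\ \text{ and }\ kW\cap W\ne\emptyset\quad\Longrightarrow\quad k\in K.\tag{3}$$
Indeed, there are $z,z'\in O\cap Z$ with $kz=z'$. Then $(kz|z')=d(o,z')\ge R_2$, so $k\in\Phi(r_2)$ by (2), and hence $k\in K$.

Property (W1) follows from (3), with $c=|K|$.

For (W2), we first show that for fixed $x\in Z$, all but finitely many $h\in H$ satisfy
$$(x|hz)\le R_1\quad\text{for all }z\in U(R_0).\tag{4}$$
Suppose that $h$ and $h'$ both violate (4), with witnesses $z$ and $z'$. Then $(hz|h'z')\ge R_1-\delta$, so $(h'^{-1}hz|z')\ge R_0$. By (2), $h'^{-1}h\in\Phi(r)$. So the exceptional set is finite.

Given $g$, let $F$ be the union of the exceptional sets for $x=go$ and $x=g^{-1}o$. Suppose $ghw=h'w'$ with $h,h'\in H\setminus F$ and $w,w'\in W$. By the definition of the Gromov product,
$$d(o,go)=(go\,|\,h'w'o)+(g^{-1}o\,|\,hwo)\le2R_1.$$
So $k=h'^{-1}gh$ satisfies the hypotheses of (3). Hence $k\in K\subset H$ and $g\in H$. This proves (W2).

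Finally, let $\gamma$ be a large power of a loxodromic element with both fixed points in $O$. Then $\gamma^n(\Gamma\setminus W)\subset W$ for all $n\ge1$, which gives (W3). Since $R_2>r$, we have $H\cap W=\emptyset$, so $\gamma^nH\subset W$. If $h\in H\cap\gamma^nH\gamma^{-n}$, then $h\gamma^n\in hW\cap W$, and $h\in K$ by (3). This gives (W4). $\square$

**Corollary 3.** *Let $M=A\rtimes\Gamma$ be a tracial crossed product and $B\subset pMp$ a regular subalgebra. If $B\prec_MA\rtimes H$ for an elliptic subgroup $H$, then $B\prec_MA$.*

*Proof.* Enlarge $H$ as in Lemma 2. By [HPV, Section 4 and Proposition 6], there are projections $z(G)\in M$, indexed by the subgroups $G<\Gamma$, such that
$$z(G)\ne0\iff B\prec_MA\rtimes G,\qquad z(gGg^{-1})=u_gz(G)u_g^*,\qquad z(G\cap G')=z(G)z(G').$$
The projections $z(\gamma^nH\gamma^{-n})$ all have the same positive trace, so two of them have nonzero product. By (W4), $B\prec_MA\rtimes G$ for a finite group $G$. Hence $B\prec_MA$. $\square$

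## 4. Normalizers do not escape along elliptic subgroups

**Proposition 4.** *Let $M=A\rtimes\Gamma$ be a $\mathrm{II}_1$ factor. Let $B\subset pMp$ be an amenable regular subalgebra, with normalizer $\mathcal G\subset\mathcal U(pMp)$. Suppose that $H<\Gamma$ and $W\subset\Gamma$ satisfy (W1)–(W3), and that $B\not\prec_MA\rtimes H$. Then for all $x,y\in M$,*
$$\inf_{F\subset H\text{ finite}}\ \sup_{v\in\mathcal G}\ \|\chi_{H\setminus F}(xvy)\|_2=0.$$

*Proof.* Let $F_j$ be an increasing sequence of finite sets with union $H$, and put $L_j=(H\setminus F_j)W$. Suppose the conclusion fails. Then there are contractions $x,y\in M$, a number $\varepsilon>0$ and $v_k\in\mathcal G$ with
$$\|\chi_{H\setminus F_j}(xv_ky)\|_2\ge\varepsilon\qquad\text{whenever }k\ge j.\tag{5}$$
Fix a free ultrafilter $\omega$ on $\mathbb N$, and put $\mathcal K=L^2(M)p$.

A *$B$-map* is a ucp map $\Psi:\ell^\infty(\Gamma)\to\mathbb B(\mathcal K)$ whose range commutes with $A$ and $B^\circ$, and which satisfies $\Psi(g\cdot f)=u_g\Psi(f)u_g^*$. We write $\Psi(S)$ for $\Psi(1_S)$.

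Such maps exist. Since $B$ is amenable, there is a conditional expectation $\mathbb E$ from $\mathbb B(\mathcal K)$ onto $(B^\circ)'$. It is $M$-bimodular, so $\Psi(f)=\mathbb E(m_f|_{\mathcal K})$ is a $B$-map, where $m_f|_{\mathcal K}$ denotes the compression of $m_f$ to $\mathcal K$. Fix this $\Psi$.

*Step 1. Every $B$-map $\Psi'$ satisfies $\inf_j\Psi'(L_j)=0$.*

Let $T$ be this decreasing limit. It commutes with $A$ and $B^\circ$. Given $h\in H$ and $j$, we have $hL_{j'}\subset L_j$ for large $j'$. Thus $u_hTu_h^*\le T$ for all $h\in H$, and so $T$ commutes with $A\rtimes H$.

If $g_1H,\dots,g_lH$ are distinct cosets, then by (W2) the sets $g_1L_j,\dots,g_lL_j$ are disjoint for large $j$. Hence $\sum_iu_{g_i}Tu_{g_i}^*\le1$. Lemma 1 gives $T=0$.

*Step 2. For every $z\in pMp$,*
$$\kappa(z):=\lim_{j\to\infty}\lim_{k\to\omega}\|\Psi(L_j)^{1/2}(xv_kz)\|_2=0.\tag{6}$$

Suppose first that $z\in\mathcal G$. The unitaries $V_k=(v_kz)^\circ$ on $\mathcal K$ commute with $M$ and normalize $B^\circ$. So the weak limit $\Psi'(f)=\lim_{k\to\omega}V_k^*\Psi(f)V_k$ is a $B$-map. By Step 1,
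$$\kappa(z)^2=\lim_j\langle\Psi'(L_j)(xp),xp\rangle=0.$$
Now $\kappa$ is a seminorm with $\kappa(z)\le\|z\|_2$. The span of $\mathcal G$ is $\|\cdot\|_2$-dense in $pMp$, because $B$ is regular. This proves (6).

*Step 3. The map $\Psi$ detects Fourier coefficients on $H$.*

Since $M$ is a factor, there are $y_1,\dots,y_l\in Mp$ with $\sum_iy_iy_i^*=1$. Let $M$ and $\Psi$ act diagonally on $\mathcal K^{\oplus l}$. The vector $\xi=(y_i)_i$ satisfies $\langle a\xi,\xi\rangle=\tau(a)$ for all $a\in M$.

By (W3), there is $g\in\Gamma$ with $\langle\Psi(g(\Gamma\setminus W))\xi,\xi\rangle\le\varepsilon^2/4$. Replacing each $y_i$ by $u_g^*y_i$, we may assume that
$$\|\Psi(\Gamma\setminus W)\xi\|\le\varepsilon/2.$$
We claim that for every contraction $a\in M$ and every $S\subset H$,
$$\|\chi_S(a)\|_2\le\sqrt c\,\|\Psi(SW)^{1/2}a\xi\|+\varepsilon/2.\tag{7}$$

It suffices to treat finite $S$. Write $w=\chi_S(a)=\sum_{h\in S}a_hu_h$ with $a_h\in A$. Then
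$$\|w\|_2^2=\langle w\xi,a\xi\rangle=\langle w\Psi(W)\xi,a\xi\rangle+\langle\Psi(\Gamma\setminus W)\xi,w^*a\xi\rangle.$$
Since $\|w^*a\xi\|=\|w^*a\|_2\le\|w\|_2$, the last term has modulus at most $\frac\varepsilon2\|w\|_2$. For the other term, use $a_hu_h\Psi(W)=\Psi(hW)a_hu_h$ to get
$$|\langle w\Psi(W)\xi,a\xi\rangle|\le\sum_{h\in S}|\langle a_hu_h\xi,\Psi(hW)a\xi\rangle|\le\|w\|_2\Big(\sum_{h\in S}\|\Psi(hW)a\xi\|^2\Big)^{1/2}.$$
By (W1),
$$\sum_{h\in S}\Psi(hW)^2\le\sum_{h\in S}\Psi(hW)\le c\,\Psi(SW).$$
This proves (7). Note that no bound on the operator norm of $w$ was needed.

*Conclusion.* Apply (7) with $a=xv_ky$ and $S=H\setminus F_j$. By (5), for $k\ge j$,
$$\frac{\varepsilon^2}{4c}\le\sum_{i=1}^l\big\|\Psi(L_j)^{1/2}\big(xv_k\,(pyy_i)\big)\big\|_2^2.$$
Since $pyy_i\in pMp$, this contradicts (6). $\square$

## 5. Commuting subalgebras

**Proposition 5.** *Let $\Gamma$ have a boundary structure, and let $\mathcal M=N\rtimes\Gamma$ be any tracial crossed product. Let $P,Q\subset p\mathcal Mp$ be commuting subalgebras with $Q\not\prec_{\mathcal M}N$. Then at least one of the following holds.*

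1. *$P\prec_{\mathcal M}N\rtimes\Gamma_d$ for some $d\in\mathcal D$.*
2. *There is a $P$-central state on $p\langle\mathcal M,e_N\rangle p$.*

*Proof.* Put $\mathcal K=L^2(\mathcal M)p$. Let $\mathcal S\subset\mathbb B(\mathcal K)$ be the von Neumann algebra generated by $N$ and $P^\circ$.

*Step 1. There is a positive operator valued probability measure $\Psi$ on $\mathcal E\sqcup\mathcal D$, with values in $\mathcal S'$, such that $\Psi(gC)=u_g\Psi(C)u_g^*$ for all Borel sets $C$.*

Choose unitaries $w_n\in Q$ with $\|E_N(xw_ny)\|_2\to0$ for all $x,y\in\mathcal M$. Bounded operators on $L^2(\mathcal M)$ act on the Hilbert space ultrapower $L^2(\mathcal M)^\omega$. Let $\mathcal H_\infty$ be the common kernel in this ultrapower of the projections $\chi_{\{g\}}$, $g\in\Gamma$. Let $\mathcal M_0\subset\mathcal M$ be the algebraic crossed product.

The space $\mathcal H_\infty$ is invariant under $\mathcal M_0$, $\mathcal M_0^\circ$ and all $m_f$. It contains the vectors $(xw_ny)_n$ for $x,y\in\mathcal M$. The operator $m_f$ vanishes on it when $f\in c_0(\Gamma)$.

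For $h\in\Gamma$, represent $C(\Omega\times\Omega)$ on $\mathcal H_\infty$ by letting $f$ act as the function $g\mapsto f(gx_0,ghx_0)$. Let $\Omega_h$ be the closed set of limit points of $(gx_0,ghx_0)$ as $g\to\infty$. If $f$ vanishes on $\Omega_h$, the corresponding function lies in $c_0(\Gamma)$. So the spectral measure of this representation is supported on $\Omega_h$.

The first marginal $e$ of this spectral measure does not depend on $h$. The second marginal is $(u_h^\circ)^*e(\cdot)u_h^\circ$. By (S), both marginals are supported on $\partial\Omega$ and have the same push-forward under $\theta$. Therefore $e_\theta:=\theta_*e$ commutes with every $u_h^\circ$. It also commutes with $N$ and $N^\circ$, and satisfies $u_ge_\theta(C)u_g^*=e_\theta(gC)$.

Define an isometry $I:\mathcal K\to\mathcal H_\infty$ by $I\xi=(\xi w_n)_n$, and put $\Psi(C)=I^*e_\theta(C)I$. Since $I$ intertwines the left actions of $\mathcal M_0$, the measure $\Psi$ is equivariant and commutes with $N$.

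It remains to check that $\Psi$ commutes with $P^\circ$. For $x,y\in\mathcal Mp$ and $a\in\mathcal M_0$ we have
$$\langle e_\theta(C)(xw_na)_n,(yw_n)_n\rangle=\langle e_\theta(C)(xw_n)_n,(yw_na^*)_n\rangle.$$
Both sides are $\|\cdot\|_2$-continuous in $a$, so the identity holds for all $a\in\mathcal M$. If $a\in P$, then $a$ commutes with $w_n$, and the identity reads $\langle\Psi(C)(xa),y\rangle=\langle\Psi(C)x,ya^*\rangle$. This proves Step 1.

If $\Psi(\{d\})\ne0$ for some $d\in\mathcal D$, then Lemma 1 gives alternative 1. From now on assume that $\Psi(\mathcal E)=1$.

*Step 2. Dilation.*

Let $(\pi,\mathcal H,V)$ be the minimal Naimark dilation of $\Psi$. Thus $\pi$ is a representation of the bounded Borel functions on $\mathcal E$ given by a spectral measure, $V:\mathcal K\to\mathcal H$ is an isometry, $\Psi(C)=V^*\pi(1_C)V$, and the vectors $\pi(f)V\xi$ are total in $\mathcal H$. The formulas
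$$U_g\,\pi(f)V\xi=\pi(g\cdot f)Vu_g\xi,\qquad\sigma(a)\,\pi(f)V\xi=\pi(f)Va\xi\quad(a\in\mathcal S)$$
define a unitary representation $U$ of $\Gamma$ and a normal representation $\sigma$ of $\mathcal S$. The latter is Arveson's commutant lifting [Ar, Theorem 1.3.1]. The representations $\sigma$ and $\pi$ commute, and $U_g\sigma(a)U_g^*=\sigma(u_gau_g^*)$.

Since $\sigma$ is normal, there is an isometry $Y:\mathcal H\to\mathcal K\otimes\ell^2$ with $Y\sigma(a)=(a\otimes1)Y$ for all $a\in\mathcal S$. Let $\mathcal N=N'\cap\mathbb B(\mathcal K)$, and put $\widetilde X=Y^*(X\otimes1)Y$ for $X\in\mathcal N$. Then $\widetilde X$ commutes with $\sigma(N)$. The map $X\mapsto\widetilde X$ is ucp, and it is $P^\circ$-bimodular with respect to $\sigma$.

*Step 3. Averaging.*

Put $\mu_\xi=\langle\Psi(\cdot)\xi,\xi\rangle$ for $\xi\in\mathcal K$. Let $\nu=\sum_{i\geq1}2^{-i}\mu_{\xi_i}$ for a dense sequence of unit vectors $\xi_i$. The measure $\nu$ has the same null sets as $\Psi$. So it is quasi-invariant, and $\mu_\xi\ll\nu$ for every $\xi$.

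Take $\eta_k$ as in (1), and put $f_{k,g}(x)=\eta_k(x)(g)^{1/2}$. Define
$$\Phi_k(X)=\sum_{g\in\Gamma}V^*\pi(f_{k,g})\,U_g\widetilde XU_g^*\,\pi(f_{k,g})V\qquad(X\in\mathcal N).$$
Since $\sum_gf_{k,g}^2=1$, this is a ucp map. By Step 2 it is $P^\circ$-bimodular, and its range commutes with $N$.

For $s\in\Gamma$, the operator $u_s\Phi_k(X)u_s^*$ is given by the same formula, with $\eta_k$ replaced by $x\mapsto s\,\eta_k(s^{-1}x)$. The Cauchy–Schwarz inequality and $|\sqrt\alpha-\sqrt\beta|^2\le|\alpha-\beta|$ give
$$|\langle(u_s\Phi_k(X)u_s^*-\Phi_k(X))\xi,\xi\rangle|\le2\|X\|\|\xi\|\Big(\int\|s\,\eta_k(s^{-1}x)-\eta_k(x)\|_1\,d\mu_\xi(x)\Big)^{1/2}.$$
The right side tends to $0$, by (1) and because $\mu_\xi\ll\nu$.

Let $\Phi$ be a pointwise weak cluster point of $(\Phi_k)$. Its range commutes with $N$ and with every $u_s$, so it lies in $(p\mathcal Mp)^\circ$. Composing $\Phi$ with the normalized trace gives a $P^\circ$-central state on $\mathcal N$.

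Finally, $T\mapsto JT^*J$ is an anti-isomorphism of $p\langle\mathcal M,e_N\rangle p$ onto $\mathcal N$ that carries $P$ onto $P^\circ$. So alternative 2 holds. $\square$

## 6. Proof of Theorem B

Let $\Gamma_1,\Gamma_2<\Gamma$ be commuting nonamenable subgroups.

**Set-up.** Choose $m$ with $1/m\le\tau(p)$. Replace $A$, $B$ and $p$ by $\mathbb M_m(\mathbb C)\otimes A$, $\mathbb M_m(\mathbb C)\otimes B$ and $1\otimes p$. The projection $q=e_{11}\otimes1$ commutes with every $u_g$. After conjugating $B\rtimes\Lambda$ by a unitary of $M$, we may assume $q\le p$. These changes do not affect the conclusion.

Let $v_s$, $s\in\Lambda$, be the canonical unitaries of $pMp=B\rtimes\Lambda$. Consider the comultiplication
$$\Delta:pMp\to pMp\mathbin{\bar\otimes}L\Lambda,\qquad\Delta(bv_s)=bv_s\otimes v_s.$$
Put
$$N=pMp\mathbin{\bar\otimes}A,\qquad\mathcal M=pMp\mathbin{\bar\otimes}M=N\rtimes\Gamma,\qquad r=\Delta(q).$$
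Then $\rho(g)=\Delta(u_gq)$ defines a homomorphism $\Gamma\to\mathcal U(r\mathcal Mr)$. The algebras $P_i=\rho(\Gamma_i)''\subset r\mathcal Mr$ commute.

**Step 1. There is no $P_i$-central state on $r\langle\mathcal M,e_N\rangle r$, for $i=1,2$.**

Let $U=\sum_sv_s\otimes e_{s,s}\in pMp\mathbin{\bar\otimes}\mathbb B(\ell^2\Lambda)$. Then
$$U^*\Delta(bv_t)U=\sum_sv_{ts}^*bv_{ts}\otimes e_{ts,s}.$$
So $\Delta(pMp)$ is contained in the injective von Neumann algebra $\mathcal I=U(B\mathbin{\bar\otimes}\mathbb B(\ell^2\Lambda))U^*$. The homomorphism $L\Gamma\to r\mathcal Ir$, $a\mapsto\Delta(aq)$, therefore extends to a ucp map $\psi:\mathbb B(\ell^2\Gamma)\to r\mathcal Ir$.

Since $A$ is amenable, $p\langle M,e_A\rangle p$ is injective. So the inclusion of $L\Lambda$ in this algebra extends to a ucp map $\phi$ on $\mathbb B(\ell^2\Lambda)$. Applying $\phi$ to matrix entries gives a ucp map
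$$\mathrm{id}\otimes\phi:pMp\mathbin{\bar\otimes}\mathbb B(\ell^2\Lambda)\to pMp\mathbin{\bar\otimes}p\langle M,e_A\rangle p\subset\langle\mathcal M,e_N\rangle.$$
This does not require $\phi$ to be normal, and $\mathrm{id}\otimes\phi$ is the identity on $pMp\mathbin{\bar\otimes}L\Lambda$.

Thus $(\mathrm{id}\otimes\phi)\circ\psi$ is a ucp map $\mathbb B(\ell^2\Gamma)\to r\langle\mathcal M,e_N\rangle r$ that sends the left regular unitary $\lambda_g$ to $\rho(g)$. Each $\lambda_g$ lies in its multiplicative domain. A $P_i$-central state would therefore pull back to a $\Gamma_i$-invariant mean on $\ell^\infty(\Gamma)$. This is impossible, since $\Gamma_i$ is nonamenable.

**Step 2. Locating $P_2$.** By Step 1, $P_1\not\prec_{\mathcal M}N$ and $P_2\not\prec_{\mathcal M}N$. Apply Proposition 5 with $Q=P_1$ and $P=P_2$. Step 1 excludes the second alternative. Hence
$$P_2\prec_{\mathcal M}N\rtimes H\tag{8}$$
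for an elliptic subgroup $H$. Enlarge $H$ as in Lemma 2.

**Step 3. Transfer.** Suppose that $B\not\prec_MA$. By Corollary 3, $B\not\prec_MA\rtimes H$, so Proposition 4 applies.

Since $P_2\not\prec_{\mathcal M}N$, there are unitaries $\Delta(w_n)$ in $P_2$, with $w_n\in qMq$, such that $\|E_N(a\Delta(w_n)a')\|_2\to0$ for all $a,a'\in\mathcal M$. Write $w_n=\sum_sb_{n,s}v_s$ with $b_{n,s}\in B$. For the normalized trace of $pMp$ we have $\sum_s\|b_{n,s}\|_2^2\le1$.

Fix $x,y\in M$, and put $X_n=(1\otimes x)\Delta(w_n)(1\otimes y)$. For every $S\subset\Gamma$,
$$\|\chi_S(X_n)\|_2^2=\sum_s\|b_{n,s}\|_2^2\,\|\chi_S(xv_sy)\|_2^2.\tag{9}$$

Let $\varepsilon>0$. Each $v_s$ normalizes $B$. So Proposition 4 gives a finite set $F\subset H$ with $\|\chi_{H\setminus F}(xv_sy)\|_2\le\varepsilon$ for all $s\in\Lambda$. By (9), $\|\chi_{H\setminus F}(X_n)\|_2\le\varepsilon$ for all $n$. Since $F$ is finite, the choice of $w_n$ gives $\|\chi_F(X_n)\|_2\to0$. As $\varepsilon$ was arbitrary, $\|E_{N\rtimes H}(X_n)\|_2\to0$.

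Since $pMp\otimes1\subset N$, bimodularity and density give $\|E_{N\rtimes H}(a\Delta(w_n)a')\|_2\to0$ for all $a,a'\in\mathcal M$. This contradicts (8). Therefore $B\prec_MA$.

For the last assertion of the theorem, take $A=\mathbb M_l(\mathbb C)\otimes L^\infty(X)$ and $B=L^\infty(Y)$. Then $B$ intertwines into the Cartan subalgebra $\mathbb C^l\otimes L^\infty(X)$. By [Po06a, Theorem A.1], it is unitarily conjugate to a corner of that subalgebra. $\square$

## 7. Mapping class groups and Out(Fₙ)

Let $G$ be one of the following groups.

- The extended mapping class group of an orientable surface of genus $g$ with $k$ punctures, where $3g+k\ge5$. Here $Z$ is the curve graph. It is hyperbolic, and pseudo-Anosov elements are WPD [MM, BFu].
- $\mathrm{Out}(F_n)$ with $n\ge3$. Here $Z$ is the free factor graph. It is hyperbolic, and fully irreducible elements are WPD [BFe].

In both cases the action of $G$ on $\mathcal E=\partial Z$ is universally amenable. For mapping class groups this is due to Kida [Ki08, Chapter 3], and the property passes to finite index overgroups. For $\mathrm{Out}(F_n)$ it is deduced in [GHL] from [BGH].

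**Proposition 6.** *The action $G\curvearrowright Z$ has a boundary structure.*

*Proof.* Let $\Omega$ be Thurston's compactification of Teichmüller space, or the compactification of Outer space. Let $\partial\Omega$ be its boundary and $x_0$ an interior point. The points of $\Omega$ are projective classes of length functions, defined on simple closed curves or on conjugacy classes of $F_n$. Call two points *comparable* if their length functions satisfy $C^{-1}\ell\le\ell'\le C\ell$ for some $C$.

For $h\in G$, the points $x_0$ and $hx_0$ are comparable. The same constant $C$ works for all pairs $(gx_0,ghx_0)$, and the inequalities pass to projective limits. Moreover, $G$ acts properly on the interior of $\Omega$. So the points $x,y$ in (S) lie in $\partial\Omega$ and are comparable. It therefore suffices to construct $\theta$ so that it is constant on comparability classes.

*Mapping class groups.* For a projective measured lamination $x$, let $\mathcal C(x)$ be the set of curves $\alpha$ with $i(x,\alpha)=0$. This set depends only on the comparability class of $x$.

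If $\mathcal C(x)=\emptyset$, then $x$ is minimal and filling. Let $\theta(x)\in\partial Z$ be its image under Klarreich's continuous equivariant map, which depends only on the support of $x$ [Kl]. Suppose $y$ is comparable to $x$. By density of weighted curves, $i(y,\cdot)\le C\,i(x,\cdot)$ on all measured laminations. So $i(y,x)=0$, and $x$ and $y$ have the same support.

If $\mathcal C(x)\ne\emptyset$, put
$$\theta(x)=\{\alpha\in\mathcal C(x):i(\alpha,\beta)=0\text{ for all }\beta\in\mathcal C(x)\}.$$
The curves in $\theta(x)$ are pairwise disjoint. The set is nonempty. Indeed, a minimal component of $x$ is either a curve, which then lies in $\theta(x)$, or it fills a proper subsurface, whose essential boundary curves lie in $\theta(x)$.

Take for $\mathcal D$ the countable set of nonempty multicurves. Their stabilizers are elliptic. The map $\theta$ is equivariant. It is Borel because each condition $i(x,\alpha)=0$ is closed.

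*The group $\mathrm{Out}(F_n)$.* The points of $\partial\Omega$ are very small $F_n$-trees. For such a tree $T$, let $\mathcal R(T)$ be the set of conjugacy classes of nontrivial proper free factors $F$ with
$$\inf\{\ell_T(a):a\in F\setminus\{1\}\}=0.$$
These are the factors that do not act freely and discretely on $T$. The set $\mathcal R(T)$ depends only on the comparability class of $T$, and each condition $F\in\mathcal R(T)$ is Borel in $T$. The tree is *arational* exactly when $\mathcal R(T)=\emptyset$. We use the following known facts.

- **(a)** The boundary $\partial Z$ is equivariantly homeomorphic to the space of arational trees modulo equality of the dual laminations
$$L(T)=\bigcap_{\varepsilon>0}\overline{\{(a^{-\infty},a^{\infty}):a\neq1,\ \ell_T(a)<\varepsilon\}}$$
[BR, Theorem 1.1].
- **(b)** The set $\mathcal R(T)$ is bounded in $Z$. Indeed, it lies within distance $1$ of the set of reducing factors of $T$, which is bounded [BR, Sections 4 and 5].
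- **(c)** The elliptic elements of $T$ are those conjugate into one of finitely many finitely generated subgroups [GL].
- **(d)** Among the proper free factors that are not elliptic in $T$ and act with dense orbits on their minimal subtree, the minimal ones form finitely many conjugacy classes ([Re]; see also [Ho]).
- **(e)** An arational tree of a free group of rank at least $2$ has dense orbits [BGH, Section 2.2].

If $T$ is arational, let $\theta(T)\in\partial Z$ be the point given by (a). Comparable trees have the same dual lamination, so they give the same point.

If $T$ is not arational, put $\theta(T)=\mathcal R(T)$. Let $\mathcal D$ be the set of all values so obtained. By (b), its stabilizers are elliptic. It remains to show that $\mathcal D$ is countable, which also implies that $\theta$ is Borel.

The set $\mathcal R(T)$ is closed under passing to larger proper free factors, so it is determined by its minimal members. The members of rank one are the elliptic cyclic free factors. By (c), they are determined by a finite list of finitely generated subgroups.

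Let $F$ be a minimal member of rank at least two. Every proper free factor of $F$ acts freely and discretely. Thus $F$ is not elliptic, and its minimal subtree is an arational $F$-tree. By (e), $F$ is one of the finitely many factors in (d).

So $\mathcal R(T)$ is determined by two finite lists of finitely generated subgroups of $F_n$. Hence $\mathcal D$ is countable. $\square$

It follows that a subgroup of $G$ is admissible whenever it contains two commuting nonamenable subgroups and a pseudo-Anosov, respectively fully irreducible, element.

### Proof of Theorem A

In genus at least $3$, the Dehn twists supported in two disjoint one-holed tori generate commuting nonamenable subgroups.

In $\mathrm{Out}(F_n)$, fix a basis $a_1,\dots,a_n$. Consider the automorphisms that fix $a_1,\dots,a_{n-1}$ and send $a_n$ to $wa_n$, respectively to $a_nw$, with $w\in\langle a_1,a_2\rangle$. They give two commuting free subgroups of rank two.

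Intersecting these subgroups with $\Gamma$, we see that $\Gamma$ is admissible. By Theorem B, every stable isomorphism of $L^\infty(X)\rtimes\Gamma$ with a factor $L^\infty(Y)\rtimes\Lambda$ preserves the Cartan subalgebras, after composition with an inner automorphism. It is therefore given by a stable orbit equivalence and a $\mathbb T$-valued $1$-cocycle.

The ambient group $G$ has infinite conjugacy classes, and $\Gamma$ is *coupling rigid* with respect to $G$. This means that every measure equivalence self-coupling of $\Gamma$ admits a $(\Gamma\times\Gamma)$-equivariant measurable map to $G$. This is the form in which measure equivalence rigidity is proved in [Ki10] for mapping class groups, and in [GH] for $\mathrm{Out}(F_n)$ (see [GH, Section 4.1]).

Exactly as in the proof of [HPV, Theorem 3], coupling rigidity implies that every stable orbit equivalence between an action of $\Gamma$ and any other action comes from a stable conjugacy [Ki11, Section 3]. This proves Theorem A. $\square$

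## 8. Further consequences

**Corollary 7.** *Let $\Gamma$ be the Torelli group, the Johnson kernel or the handlebody group of a closed surface of genus at least $3$. Every stable W\*-equivalence between an action of $\Gamma$ and any other action comes from a stable orbit equivalence.*

Thus the orbit equivalence superrigidity theorems of [CK] and [HeHo] for these groups hold with W\*-equivalence in place of orbit equivalence.

*Proof.* The first two groups contain all twists about separating curves, and the third contains all twists about meridians. Each of these two families of curves contains a filling pair. This gives a pseudo-Anosov element by Thurston's construction.

Each family also contains two intersecting pairs that lie in disjoint subsurfaces. For separating curves, use two disjoint two-holed tori. For meridians, use two disjoint four-holed spheres bounded by meridians. Powers of the corresponding twists generate two commuting nonabelian free groups. So $\Gamma$ is admissible, and Theorem B applies. $\square$

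**Corollary 8.** *Let $\Gamma$ be admissible with infinite conjugacy classes, for instance a group as in Theorem A. Then $L\Gamma$ is prime, and no amplification of $L\Gamma$ is a group measure space factor.*

*Proof.* The second assertion is Theorem B with $A=\mathbb M_l(\mathbb C)$.

Suppose $L\Gamma=P\mathbin{\bar\otimes}Q$ for $\mathrm{II}_1$ factors $P$ and $Q$. We may assume that $P$ is nonamenable. Since $P$ is regular and diffuse, Corollary 3 excludes the first alternative of Proposition 5, applied with $N=\mathbb C$. The second alternative gives a hypertrace for $P$, contradicting nonamenability. $\square$

**Remark.** The argument also recovers the superrigidity theorem of [HPV]. In Section 6, the boundary structure and the commuting subgroups served only to obtain (8) for one nonamenable subgroup $\Gamma_2$. For an amalgam acting on its Bass–Serre tree, (8) holds for any infinite property (T) subgroup $\Gamma_2$, with $H$ a vertex group, by [IPP] (see [PV10, Theorem 5.4]).

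The groups in [HPV, Theorem 3] are doubles $G*_\Sigma G$ in which some finite intersection $\bigcap_jg_j\Sigma g_j^{-1}$, with $g_j\in G$, is finite. Take the cosets $g_j\Sigma$ distinct, and read the letters $g_{j-1}^{-1}g_j$ alternately in the two copies of $G$. This gives a segment of the tree with finite stabilizer, and hence a WPD element [MO].

## References

[AD] C. Abbott, F. Dahmani, *Property $P_{naive}$ for acylindrically hyperbolic groups*, Math. Z. 291 (2019).

[ADR] C. Anantharaman-Delaroche, J. Renault, *Amenable groupoids*, Monogr. Enseign. Math. 36 (2000).

[Ar] W. Arveson, *Subalgebras of C\*-algebras*, Acta Math. 123 (1969).

[BC] R. Boutonnet, A. Carderi, *Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups*, Geom. Funct. Anal. 25 (2015).

[BFe] M. Bestvina, M. Feighn, *Hyperbolicity of the complex of free factors*, Adv. Math. 256 (2014).

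[BFu] M. Bestvina, K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002).

[BGH] M. Bestvina, V. Guirardel, C. Horbez, *Boundary amenability of Out(F_N)*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[BIP] R. Boutonnet, A. Ioana, J. Peterson, *Properly proximal groups and their von Neumann algebras*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[BR] M. Bestvina, P. Reynolds, *The boundary of the complex of free factors*, Duke Math. J. 164 (2015).

[CIK] I. Chifan, A. Ioana, Y. Kida, *W\*-superrigidity for arbitrary actions of central quotients of braid groups*, Math. Ann. 361 (2015).

[CK] I. Chifan, Y. Kida, *OE and W\* superrigidity results for actions by surface braid groups*, Proc. Lond. Math. Soc. 111 (2015).

[GH] V. Guirardel, C. Horbez, *Measure equivalence rigidity of Out(F_N)*, arXiv:2103.03696.

[GHL] V. Guirardel, C. Horbez, J. Lécureux, *Cocycle superrigidity from higher rank lattices to Out(F_N)*, J. Mod. Dyn. 18 (2022).

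[GL] D. Gaboriau, G. Levitt, *The rank of actions on ℝ-trees*, Ann. Sci. Éc. Norm. Supér. 28 (1995).

[HeHo] S. Hensel, C. Horbez, *Measure equivalence rigidity of the handlebody groups*, arXiv:2111.10064.

[HHL] C. Horbez, J. Huang, J. Lécureux, *Proper proximality in non-positive curvature*, Amer. J. Math. 145 (2023).

[Ho] C. Horbez, *A short proof of Handel and Mosher's alternative for subgroups of Out(F_N)*, Groups Geom. Dyn. 10 (2016).

[HoHu] C. Horbez, J. Huang, *Measure equivalence rigidity among the Higman groups*, arXiv:2206.00884.

[HPV] C. Houdayer, S. Popa, S. Vaes, *A class of groups for which every action is W\*-superrigid*, Groups Geom. Dyn. 7 (2013).

[Io] A. Ioana, *Cartan subalgebras of amalgamated free product II₁ factors*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[IPP] A. Ioana, J. Peterson, S. Popa, *Amalgamated free products of weakly rigid factors and calculation of their symmetry groups*, Acta Math. 200 (2008).

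[Ki08] Y. Kida, *The mapping class group from the viewpoint of measure equivalence theory*, Mem. Amer. Math. Soc. 196 (2008).

[Ki10] Y. Kida, *Measure equivalence rigidity of the mapping class group*, Ann. of Math. 171 (2010).

[Ki11] Y. Kida, *Rigidity of amalgamated free products in measure equivalence*, J. Topol. 4 (2011).

[KKN] M. Kaluba, D. Kielak, P. Nowak, *On property (T) for Aut(Fₙ) and SLₙ(ℤ)*, Ann. of Math. 193 (2021).

[Kl] E. Klarreich, *The boundary at infinity of the curve complex and the relative Teichmüller space*, Groups Geom. Dyn. 16 (2022).

[KNO] M. Kaluba, P. Nowak, N. Ozawa, *Aut(F₅) has property (T)*, Math. Ann. 375 (2019).

[MM] H. Masur, Y. Minsky, *Geometry of the complex of curves I: hyperbolicity*, Invent. Math. 138 (1999).

[MO] A. Minasyan, D. Osin, *Acylindrical hyperbolicity of groups acting on trees*, Math. Ann. 362 (2015).

[Oz] N. Ozawa, *Solid von Neumann algebras*, Acta Math. 192 (2004).

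[Po06a] S. Popa, *On a class of type II₁ factors with Betti numbers invariants*, Ann. of Math. 163 (2006).

[Po06b] S. Popa, *Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups I*, Invent. Math. 165 (2006).

[PV10] S. Popa, S. Vaes, *Group measure space decomposition of II₁ factors and W\*-superrigidity*, Invent. Math. 182 (2010).

[PV14] S. Popa, S. Vaes, *Unique Cartan decomposition for II₁ factors arising from arbitrary actions of free groups*, Acta Math. 212 (2014); and *… of hyperbolic groups*, J. Reine Angew. Math. 694 (2014).

[Re] P. Reynolds, *Reducing systems for very small trees*, arXiv:1211.3378.
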